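\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ew}{\mathbf{E}}
\newcommand{\Pw}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\title[Edge Localization on Graphs of Bounded Degree]{Anderson Localization at the Spectral Edge\\ on Arbitrary Graphs of Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Anderson model on an arbitrary infinite connected graph of bounded degree, with independent non-negative potentials of bounded density. We prove exponential and strong dynamical localization in an interval $[0,E_0)$ which depends only on the bounds for the degree and the density. Nothing is assumed about volume growth. In particular, the bottom of the spectrum is localized at every disorder on the Cayley graphs of all infinite finitely generated amenable groups. Earlier results required polynomial growth. At weak disorder $\lambda$, the interval reaches the mean of the potential up to an error $O(\lambda^{4/3}|\log\lambda|)$. We also prove edge localization for quantum graphs of bounded degree.
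\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The Anderson model describes a quantum particle which hops on a graph and feels a random potential. Two regimes of localization are classical. At large disorder, the fractional moment method of \cite{AM} gives pure point spectrum on any graph of bounded degree; see \cite{T} for extensions. At arbitrary disorder one expects localization near the bottom of the spectrum, and this is much more sensitive to the geometry. On $\Z^d$ it goes back to \cite{FS}; see also \cite{ASFH} and, for weak disorder, \cite{Kl}, \cite{El}. It was proved for quantum graphs over $\Z^d$ in \cite{EHS} and \cite{Sa}, and for quantum graphs of polynomial growth in \cite{Sc}. The most general result for discrete graphs that we know of is due to Shou, Wang and Zhang \cite{SWZ}. It requires Ahlfors regular, hence polynomial, volume growth.

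The standard proofs weigh a Lifshitz tail against the volume of a ball, and some restriction on the geometry is necessary. On a regular tree with weak bounded disorder, Aizenman and Warzel \cite{AW1}, \cite{AW2} showed that the spectrum near the edge is purely absolutely continuous. This leaves open the amenable graphs of faster than polynomial growth, such as the Cayley graphs of the lamplighter, solvable Baumslag--Solitar and Grigorchuk groups. Antunovi\'c and Veseli\'c \cite{AV} obtained Lifshitz tails for percolation Hamiltonians on amenable Cayley graphs. They pointed out that, for the Anderson model, it is unclear whether even the usual proof of Lifshitz tails extends to this class.

In this paper we settle the question of edge localization on amenable Cayley graphs, for potentials with a bounded density. The estimate behind this holds on every graph of bounded degree.

We first describe the model. Let $X$ be an infinite connected graph with degrees at most $\Delta$, let $d$ be the graph distance, and put
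\[
H=L+V,\qquad (Lf)(x)=\sum_{y\sim x}\big(f(x)-f(y)\big),
\]
acting in $\ell^2(X)$. We assume throughout that the $V_x$ are \emph{independent and non-negative, with densities bounded by $K$}. They need not be bounded or identically distributed. For $I\subset\R$ let
\[
Q(x,y;I):=\sup_{|f|\le \one_I}|\langle\delta_x,f(H)\delta_y\rangle|,
\]
where $f$ runs over Borel functions.

\begin{thm}\label{thm:main}
There exist $E_0,\gamma,C>0$, depending only on $\Delta$ and $K$, such that for $I=[0,E_0)$,
\begin{equation}\label{eq:loc}
\sup_{x\in X}\ \sum_{y\in X}\ee^{\gamma d(x,y)}\,\EE\,Q(x,y;I)\le C .
\end{equation}
Almost surely, the range of $\one_I(H)$ has an orthonormal basis of eigenfunctions $\psi$ of $H$, each of which satisfies $\sum_y \ee^{\gamma d(x,y)}|\psi(y)|<\infty$ for all $x$.
\end{thm}

Since $Q\le1$, the bound \eqref{eq:loc} implies strong dynamical localization with exponential weights:
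\[
\EE\,\sup_{t\in\R}\big\|\ee^{\gamma d(x,\cdot)/2}\,\ee^{-itH}\one_I(H)\delta_x\big\|^2\le C .
\]
On a tree at weak disorder, $I$ lies below the spectrum, in agreement with \cite{AW1}. On amenable graphs with enough symmetry this cannot happen. Recall that $X$ is \emph{amenable} if it has finite subsets $S$ whose edge boundary is an arbitrarily small fraction of $|S|$. It is \emph{quasi-transitive} if its automorphism group has finitely many orbits.

\begin{coro}\label{cor:amen}
Let $X$ be amenable and quasi-transitive, for instance a Cayley graph of an infinite finitely generated amenable group. Let the $V_x$ be i.i.d., with a bounded density whose support has minimum $0$. Then almost surely $\inf\sigma(H)=0$, and $H$ exhibits exponential and strong dynamical localization near $0$.
\end{coro}

Our second theorem gives the size of the interval at weak disorder. It involves the condition
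\begin{equation}\label{eq:green}
\sup_{x}\,(L+\varepsilon)^{-1}(x,x)\le A\varepsilon^{-\alpha}\qquad(0<\varepsilon\le1),
\end{equation}
where $A\ge1$ and $0\le\alpha\le\frac12$. This \emph{always} holds with $A=1$ and $\alpha=\frac12$ (Lemma~\ref{lem:ray}). It holds with $\alpha=0$ if $X$ is transient and quasi-transitive.

\begin{thm}\label{thm:weak}
Assume \eqref{eq:green}. Let $V_x=\lambda\omega_x$, where the $\omega_x\in[0,1]$ are independent, with densities bounded by $K_0$ and means at least $m$. There exist $C_0=C_0(\Delta,A)$ and $\lambda_0=\lambda_0(\Delta,A,K_0)>0$ such that for $0<\lambda<\lambda_0$ the conclusions of Theorem~\ref{thm:main} hold with
\[
E_0=\lambda m-C_0\,\lambda^{2/(1+\alpha)}\,|\log\lambda|,
\]
and with $\gamma$ and $C$ depending also on $\lambda$.
\end{thm}

Thus the error term is $O(\lambda^{4/3}|\log\lambda|)$ on every graph, and $O(\lambda^2|\log\lambda|)$ on transient quasi-transitive ones. On $\Z^d$, an interval of the form $[0,\lambda m-\lambda^{1+\eta}]$ was obtained by Klopp \cite{Kl}. On $\Z^3$, the result of Elgart \cite{El} is more precise than ours.

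Finally, let $\Gamma$ be the metric graph obtained by identifying each edge of $X$ with $[0,1]$. Let $\omega_e\in[0,q]$ be independent variables indexed by the edges, with densities bounded by $K$. Let $H^\Gamma$ be the operator in $L^2(\Gamma)$ associated with the form
\[
\sum_e\int_0^1\big(|\psi_e'|^2+\omega_e|\psi_e|^2\big)
\]
on continuous $W^{1,2}$ functions. We write $\chi_e$ for the indicator function of an edge $e$.

\begin{thm}\label{thm:qg}
There exist $E_0,\gamma,C>0$, depending only on $\Delta$, $K$ and $q$, such that for $I=[0,E_0)$,
\[
\sup_e\ \sum_{e'}\ee^{\gamma d(e,e')}\,\EE\sup_{|f|\le\one_I}\|\chi_e f(H^\Gamma)\chi_{e'}\|\le C .
\]
Almost surely, the range of $\one_I(H^\Gamma)$ has an orthonormal basis of exponentially decaying eigenfunctions.
\end{thm}

Theorems~\ref{thm:main} and \ref{thm:weak} are proved in Section~\ref{sec:dyn}, and Theorem~\ref{thm:qg} in Section~\ref{sec:qg}. Our starting point is an idea of Sabri \cite[Section 7]{Sa}. He derives Lifshitz-type asymptotics from a Cheeger inequality, which bounds the spectral gap of a connected graph by the inverse square of its total length. This bound ignores the shape of the graph: a line is the worst case. Sabri applies it to cubes and then runs a multiscale analysis, which needs polynomial growth. We apply the same principle to the trace of a random walk. The trace of an $n$-step walk has at most $n+1$ vertices on any graph, so balls never enter the estimate which has to be small.

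The other ingredients have the following origins. The a priori bound, the decoupling by depleted Green functions and the passage to eigenfunction correlators come from \cite{AM}, \cite{ASFH} and \cite{A}. The link between Lifshitz tails and the range of a walk is classical; see \cite{DV}. The role of $\ell^1$ bounds, and of fractional exponents close to $1$, appears in \cite{A} and \cite{AW2}. It is this last point which makes us assume a bounded density. The singular H\"older continuous laws allowed in \cite{Sa} are not covered here.

\section{Finite-volume operators and random walks}\label{sec:model}

\subsection{Finite-volume operators}
For finite $\Lambda\subset X$, let $H_\Lambda=\one_\Lambda H\one_\Lambda$ act in $\ell^2(\Lambda)$. Put
\[
G_\Lambda(x,y)=G_\Lambda(x,y;E):=\langle\delta_x,(H_\Lambda-E)^{-1}\delta_y\rangle ,
\]
with the value $0$ if $x$ or $y$ lies outside $\Lambda$. For fixed real $E$, all these Green functions exist almost surely, because $\det(H_\Lambda-E)$ is a non-zero polynomial in the $V_x$.

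An integer $n\ge2$ plays the role of a length scale. It is always tied to the fractional exponent by
\[
s:=1-\frac1n .
\]
The kernel to be estimated is
\[
F_E(x,y):=\sup_{\Lambda\text{ finite}}\EE\,|G_\Lambda(x,y;E)|^s .
\]
For non-negative kernels we use the submultiplicative norm
\[
\|F\|_\gamma:=\sup_x\sum_y\ee^{\gamma d(x,y)}F(x,y).
\]

\begin{lem}\label{lem:iter}
Let $F,k$ be non-negative kernels on $X$ with $F\le B<\infty$. Assume that $\sum_vk(x,v)\le\frac14$ for all $x$, that $k(x,v)=0$ for $d(x,v)>n+1$, and that
\[
F(x,y)\le\sum_vk(x,v)F(v,y)\qquad\text{whenever }d(x,y)>n .
\]
Then $\|F\|_\gamma\le4B\Delta^{n+1}$ for $\gamma=\frac{\log2}{n+1}$.
\end{lem}
\begin{proof}
This is proved in Section~\ref{sec:app}.
\end{proof}

The next lemma shows that Corollary~\ref{cor:amen} follows from Theorem~\ref{thm:main}, and that Theorem~\ref{thm:qg} has a similar consequence.

\begin{lem}\label{lem:spec}
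Let $X$ be amenable and quasi-transitive. If the $V_x$ are i.i.d.\ with law $\mu$, then $\supp\mu\subset\sigma(H)\subset[0,\infty)$ almost surely. If the $\omega_e$ are i.i.d.\ and $0$ belongs to the support of their law, then $\inf\sigma(H^\Gamma)=0$ almost surely.
\end{lem}
\begin{proof}
This is proved in Section~\ref{sec:app}.
\end{proof}

\subsection{The random walk}
The matrix $P:=1-L/\Delta$ is symmetric and stochastic, and its non-zero entries are at least $1/\Delta$. A \emph{path} is a sequence $w=(w_0,\dots,w_n)$ with
\[
p(w):=\prod_{j<n}P(w_j,w_{j+1})>0 .
\]
Since $p(w)\ge\Delta^{-n}$, our choice of $s$ gives
\begin{equation}\label{eq:entropy}
p(w)^s\le\Delta\,p(w).
\end{equation}
We write $\Pw_x$ and $\Ew_x$ for probability and expectation under the weights $p(w)$, with $w_0=x$. The symbols $\PP$ and $\EE$ are reserved for the potential. Define the local times, their maximum and the range by
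\[
\ell_u:=\#\{0\le j<n:w_j=u\},\qquad \ell_*:=\max_u\ell_u,\qquad R:=\#\{u:\ell_u\ge1\}.
\]
Note that $\sum_u\ell_u=n$, so that $R\,\ell_*\ge n$.

For $0\le E\le1$ put
\[
\theta_u:=\frac{\Delta}{\Delta+V_u-E}\ \le\ \bar\theta:=\frac{\Delta}{\Delta-E},
\]
and
\begin{equation}\label{eq:Z}
\Phi(w):=\max_{T\subset X,\ |T|\le2}\ \prod_{u\in T}\bar\theta^{\,s\ell_u}\prod_{u\notin T}\EE\,\theta_u^{\,s\ell_u},
\qquad Z_n(E):=\sup_x\Ew_x\Phi .
\end{equation}
Thus $Z_n$ is the mean weight of a walk which is damped by the potential, except at two vertices. We introduce the property
\[
8\Delta^2n^2(1+6K)\,Z_n(E)\le1 . \tag{\textsf{ILS}$\,:n,E$}
\]

\subsection{Strategy}
The proof has four steps.
\begin{enumerate}
\item Expand the Green function over paths of length $n$, and remove the trace of each path from the graph (Section~\ref{sec:gre}). By \eqref{eq:entropy}, taking the $s$-th power of each term costs only a constant.
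\item Average over two potential variables to separate the weight of the path from the remaining Green function (Section~\ref{sec:weg}). This costs a power of $n$.
\item Show that the potential damps the walk by more than any power of $n$, so that (\textsf{ILS}) holds (Section~\ref{sec:ils}).
\item Deduce that $\|F_E\|_\gamma$ is bounded (Section~\ref{sec:decay}), and pass to the dynamics by an inequality which is linear in $F_E$ (Section~\ref{sec:dyn}).
\end{enumerate}
Linearity matters in the last step. On a graph of exponential growth, a fractional power of a summable kernel need not be summable.

\section{Geometric Resolvent Equations}\label{sec:gre}

We need two identities. They are valid whenever the Green functions in them exist.

\begin{lem}\label{lem:gre}
Let $\Lambda$ be finite, $x,y\in\Lambda$ and $0\le E\le1$. If $d(x,y)>n$, then
\[
G_\Lambda(x,y)=\sum_{w\subset\Lambda,\ w_0=x}p(w)\prod_u\theta_u^{\,\ell_u}\ G_\Lambda(w_n,y). \tag{\textsf{GRE.1}}
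\]
If $S\subset\Lambda$, $z\in S$ and $y\notin S$, then
\[
G_\Lambda(z,y)=\sum_{v\in S}\ \sum_{v'\sim v}G_\Lambda(z,v)\,G_{\Lambda\setminus S}(v',y). \tag{\textsf{GRE.2}}
\]
\end{lem}
\begin{proof}
We have $H-E=(\Delta+V-E)-\Delta P$. Hence, for $u\in\Lambda\setminus\{y\}$,
\[
G_\Lambda(u,y)=\theta_u\sum_{u'}P(u,u')G_\Lambda(u',y).
\]
A path of length $n$ from $x$ cannot reach $y$, so we may iterate this $n$ times. This gives (\textsf{GRE.1}).

Next, the function $\varphi=G_{\Lambda\setminus S}(\cdot,y)$ vanishes on $S$ and satisfies
\[
(H_\Lambda-E)\varphi=\delta_y-\sum_{v\in S}\Big(\sum_{v'\sim v}\varphi(v')\Big)\delta_v .
\]
Applying $(H_\Lambda-E)^{-1}$ and evaluating at $z$ gives (\textsf{GRE.2}).
\end{proof}

\section{Wegner-Type Estimate}\label{sec:weg}

The following is the a priori bound of the fractional moment method \cite{AM}. We include a proof because we need to know how the constant depends on $s$.

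\begin{lem}\label{lem:weg}
Let $\Lambda$ be finite, $x,y\in\Lambda$ and $E\in\R$. Almost surely,
\[
\EE\big(|G_\Lambda(x,y)|^s\ \big|\ (V_u)_{u\ne x,y}\big)\le n(1+6K).
\]
\end{lem}
\begin{proof}
It is enough to show that $|G_\Lambda(x,y)|>t$ has conditional probability at most $6K/t$. Indeed, the conditional moment is then at most $(6K)^s/(1-s)\le n(1+6K)$.

If $x=y$, then $G_\Lambda(x,x)=(V_x-\Sigma)^{-1}$, where $\Sigma$ is real and does not depend on $V_x$. The probability is at most $2K/t$.

If $x\ne y$, the Schur complement formula gives
\[
|G_\Lambda(x,y)|=\frac{|b|}{|\xi\eta-b^2|},\qquad \xi=V_x-c,\quad\eta=V_y-c',
\]
where $b,c,c'$ are real and depend on neither $V_x$ nor $V_y$. We may assume $b\neq0$. On the event $|\eta|\ge|b|$ we have $|G_\Lambda(x,y)|\le|\xi-b^2/\eta|^{-1}$. Integrating over $\xi$ first, this event contributes at most $2K/t$. The same holds for the event $|\xi|\ge|b|$. If $|\xi|,|\eta|<|b|$, then $|G_\Lambda(x,y)|\le(|b|-|\xi|)^{-1}$, which contributes at most $2K/t$ again.
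\end{proof}

\section{Initial Length Scale Estimate}\label{sec:ils}

In this section we prove (\textsf{ILS}). The only geometric input is the next lemma, which replaces the Cheeger inequality used in \cite{Sa}.

\begin{lem}\label{lem:ray}
For all $f\in\ell^2(X)$ and $x\in X$,
\begin{equation}\label{eq:ray}
|f(x)|^2\le2\,\langle f,Lf\rangle^{1/2}\|f\| .
\end{equation}
Consequently, \eqref{eq:green} holds with $A=1$ and $\alpha=\frac12$.
\end{lem}
\begin{proof}
Since $X$ is infinite, connected and locally finite, it contains a self-avoiding ray $x=x_0,x_1,\dots$ Put $f_j=f(x_j)$. Then
\[
|f_0|^2=\sum_{j\ge0}\big(|f_j|^2-|f_{j+1}|^2\big)\le\sum_{j\ge0}|f_j-f_{j+1}|\,\big(|f_j|+|f_{j+1}|\big),
\]
and \eqref{eq:ray} follows from the Cauchy--Schwarz inequality. The right side of \eqref{eq:ray} is at most $\varepsilon^{-1/2}\langle f,(L+\varepsilon)f\rangle$. For $f=(L+\varepsilon)^{-1}\delta_x$ this reads $f(x)^2\le\varepsilon^{-1/2}f(x)$.
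\end{proof}

Summing \eqref{eq:ray} over a set of $N$ vertices shows that its lowest Dirichlet eigenvalue is at least $(2N)^{-2}$, whatever its shape. This is the analogue of the gap bound in \cite{Sa}. We use it in the following form, which says that the walk does not concentrate on few vertices.

\begin{lem}\label{lem:local}
Assume \eqref{eq:green}. Then for every $x$,
\[
\Ew_x\exp\Big(\frac{\ell_*}{60\,\Delta An^\alpha}\Big)\le3n .
\]
\end{lem}
\begin{proof}
Put $g:=6\Delta An^\alpha$. As operators,
\[
1-\Big(1-\frac1n\Big)P=\frac1n+\Big(1-\frac1n\Big)\frac L\Delta\ \ge\ \frac{L+n^{-1}}{2\Delta}.
\]
Also $(1-\frac1n)^j\ge\ee^{-1}$ for $j<n$. Hence
\[
\Ew_x\ell_x\le\ee\sum_{j\ge0}\Big(1-\frac1n\Big)^jP^j(x,x)\le2\ee\Delta\,(L+n^{-1})^{-1}(x,x)\le g .
\]
Let $k_0=\lceil2g\rceil\le3g$, so that $\Pw_x(\ell_x>k_0)\le\frac12$. For integers $k,k'\ge0$, the strong Markov property at the $(k+1)$-st visit to $x$ gives
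\[
\Pw_x(\ell_x>k+k')\le\Pw_x(\ell_x>k)\,\Pw_x(\ell_x>k').
\]
Thus $\Pw_x(\ell_x>t)\le2^{-\lfloor t/k_0\rfloor}\le2\ee^{-t/(5g)}$ for all $t\ge0$ and all $x$.

If $\ell_*>t$, there is a time $i<n$ from which on the walk visits $w_i$ more than $t$ times before time $n$. By the Markov property, $\Pw_x(\ell_*>t)\le2n\,\ee^{-t/(5g)}$. Integrating this tail gives $\Ew_x\ee^{\ell_*/(10g)}\le1+2n$.
\end{proof}

\begin{coro}\label{cor:range}
For $0<\kappa<1$ and every $x$,
\[
\Ew_x\kappa^R\le\kappa^{n^{1/4}}+3n\exp\big(-n^{1/4}/(60\Delta)\big).
\]
\end{coro}
\begin{proof}
If $R<n^{1/4}$, then $\ell_*>n^{3/4}$. Apply Lemma~\ref{lem:local} with $A=1$, $\alpha=\frac12$, and use Markov's inequality.
\end{proof}

\begin{thm}\label{thm:ils1}
There exists $n=n(\Delta,K)$ such that \emph{(\textsf{ILS}$\,:n,E$)} holds for all $E\in[0,1/n]$.
\end{thm}
\begin{proof}
The density bound gives $\PP\big(V_u\ge1/(2K)\big)\ge\frac12$. Therefore
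\[
\EE\Big(\frac{\Delta}{\Delta+V_u}\Big)^{1/2}\le\kappa:=\frac12+\frac12\Big(1+\frac1{2K\Delta}\Big)^{-1/2}<1 .
\]
We have $\theta_u/\bar\theta\le\Delta/(\Delta+V_u)\le1$ and $s\ge\frac12$. So $\EE\,\theta_u^{\,s\ell_u}\le\kappa\,\bar\theta^{\,\ell_u}$ whenever $\ell_u\ge1$. For $E\le1/n$ we also have $\bar\theta^{\,n}\le(1-\frac1{2n})^{-n}\le2$, because $\Delta\ge2$. Thus
\[
\Phi(w)\le2\kappa^{R-2}.
\]
By Corollary~\ref{cor:range}, $n^2\sup_{0\le E\le1/n}Z_n(E)$ tends to $0$, at a rate which depends only on $\Delta$ and $K$.
\end{proof}

\begin{thm}\label{thm:ils2}
In the setting of Theorem~\ref{thm:weak}, let $K=K_0/\lambda$ and
\[
n=\Big\lfloor\frac{\lambda^{-2/(1+\alpha)}}{180\,\Delta A}\Big\rfloor,\qquad\varepsilon=\frac{16\Delta|\log\lambda|}{n}.
\]
If $\lambda<\lambda_0(\Delta,A,K_0)$, then \emph{(\textsf{ILS}$\,:n,E$)} holds for all $E\in[0,\lambda m-\varepsilon]$.
\end{thm}
\begin{proof}
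As $2/(1+\alpha)\ge4/3$, we may assume that $\lambda\le1$, $n\ge2$ and $\lambda n\ge1$. Write $\theta_u=(1+t_u)^{-1}$, where $t_u=(\lambda\omega_u-E)/\Delta$. Then $|t_u|\le\lambda/2$, so
\[
\theta_u\le\exp(-t_u+t_u^2)\le\exp(-t_u+\lambda^2).
\]
The variable $t_u$ has mean at least $\varepsilon/\Delta$ and ranges in an interval of length at most $\lambda$. Hoeffding's lemma gives, for integers $\ell\ge0$,
\[
\EE\,\theta_u^{\,s\ell}\le\exp\Big(-\frac{s\varepsilon\ell}{\Delta}+\frac{\lambda^2\ell^2}{8}+\lambda^2\ell\Big)\le\exp\Big(-\frac{\varepsilon\ell}{2\Delta}+2\lambda^2\ell^2\Big).
\]
Since $E\le\lambda-\varepsilon$, we also have
\[
\bar\theta^{\,s\ell}\le\exp\Big(\frac{sE\ell}{\Delta}+\lambda^2\ell\Big)\le\exp\Big(-\frac{\varepsilon\ell}{2\Delta}+\frac{\lambda\ell}2+2\lambda^2\ell^2\Big).
\]
Now $\sum_u\ell_u=n$, $\sum_u\ell_u^2\le n\ell_*$ and $\lambda\le\lambda^2n$. Hence
\[
\Phi(w)\le\exp\Big(-\frac{\varepsilon n}{2\Delta}+\lambda\ell_*+2\lambda^2n\ell_*\Big)\le\lambda^8\exp(3\lambda^2n\,\ell_*).
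\]
Our choice of $n$ ensures that $3\lambda^2n\le(60\Delta An^\alpha)^{-1}$. So $Z_n(E)\le3n\lambda^8$ by Lemma~\ref{lem:local}. As $n\le\lambda^{-2}$, the left side of (\textsf{ILS}) is at most $24\Delta^2(1+6K_0)\lambda$.
\end{proof}

\section{Decay of the Green Function}\label{sec:decay}

We now show that (\textsf{ILS}) is a finite-volume criterion. The decoupling follows \cite{ASFH}, except that the depleted set changes with the path.

\begin{thm}\label{thm:decay}
Let $0\le E\le1$ and assume \emph{(\textsf{ILS}$\,:n,E$)}. Then
\[
\|F_E\|_\gamma\le4n(1+6K)\Delta^{n+1}\qquad\text{for }\gamma=\frac{\log2}{n+1}.
\]
\end{thm}
\begin{proof}
Put $B=n(1+6K)$, so that $F_E\le B$ by Lemma~\ref{lem:weg}. Let $x,y\in\Lambda$ with $d(x,y)>n$. For a path $w$ starting at $x$, let $S(w)=\{w_0,\dots,w_n\}$. This set does not contain $y$.

Insert (\textsf{GRE.2}), with $S=S(w)$ and $z=w_n$, in (\textsf{GRE.1}). By the subadditivity of $t\mapsto t^s$ and \eqref{eq:entropy},
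\[
|G_\Lambda(x,y)|^s\le\Delta\sum_{w\subset\Lambda,\ w_0=x}p(w)\sum_{v\in S(w)}\sum_{v'\sim v}\ \prod_u\theta_u^{\,s\ell_u}\ |G_\Lambda(w_n,v)|^s\,|G_{\Lambda\setminus S(w)}(v',y)|^s .
\]
Fix $w,v,v'$ and let $T=\{w_n,v\}\subset S(w)$. For $u\in T$ we bound $\theta_u$ by $\bar\theta$. After this, $G_\Lambda(w_n,v)$ is the only factor which depends on $(V_u)_{u\in T}$. By Lemma~\ref{lem:weg}, integrating over these variables replaces that factor by at most $B$.

The remaining random factors are the $\theta_u^{\,s\ell_u}$ with $u\in S(w)\setminus T$, and $|G_{\Lambda\setminus S(w)}(v',y)|^s$. They are independent, because the last one involves only the potential outside $S(w)$. By \eqref{eq:Z}, the term labelled by $w,v,v'$ thus has expectation at most $B\,\Phi(w)F_E(v',y)$.

We now drop the restriction $w\subset\Lambda$ and take the supremum over $\Lambda$. This gives $F_E(x,y)\le\sum_{v'}k(x,v')F_E(v',y)$, where
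\[
k(x,v'):=\Delta B\ \Ew_x\big[\Phi(w)\,\#\{v\in S(w):v\sim v'\}\big].
\]
This kernel vanishes for $d(x,v')>n+1$. Since $|S(w)|\le n+1\le2n$,
\[
\sum_{v'}k(x,v')\le2n\Delta^2B\,Z_n(E)\le\tfrac14
\]
by (\textsf{ILS}). The theorem follows from Lemma~\ref{lem:iter}.
\end{proof}

\section{Dynamical and Exponential Localization}\label{sec:dyn}

We pass from Green functions to eigenfunction correlators by the rank-one argument of \cite{A}.

\begin{lem}\label{lem:corr}
Let $I=[0,E_0)$ and $x\ne y$. Then
\begin{equation}\label{eq:corr}
\EE\,Q(x,y;I)\le\frac K2\int_I\Big(\sum_{x'\sim x}F_E(x',y)+\sum_{y'\sim y}F_E(x,y')\Big)\,\dd E .
\end{equation}
\end{lem}
\begin{proof}
Let $\Lambda\ni x,y$ be finite, and let $\Pi_E$ be the eigenprojections of $H_\Lambda$. Put
\[
Q_\Lambda(x,y)=\sum_{E\in I}|\Pi_E(x,y)|,\qquad q_\Lambda(x,y)=\sum_{E\in I}\Pi_E(x,x)^{1-s}\,|\Pi_E(x,y)|^s .
\]
Since $|\Pi_E(x,y)|^2\le\Pi_E(x,x)\Pi_E(y,y)$, we have
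\begin{equation}\label{eq:sym}
Q_\Lambda(x,y)\le\tfrac12\big(q_\Lambda(x,y)+q_\Lambda(y,x)\big).
\end{equation}

Fix the potential outside $x$. The Schur complement formula gives
\[
G_\Lambda(x,x;z)=\frac1{V_x-\Sigma(z)},\qquad G_\Lambda(y,x;z)=\frac{\tau(z)}{V_x-\Sigma(z)},
\]
where
\[
\tau(z)=\sum_{x'\sim x}G_{\Lambda\setminus\{x\}}(y,x';z),\qquad
\Sigma(z)=z-\deg x+\sum_{x',x''\sim x}G_{\Lambda\setminus\{x\}}(x',x'';z).
\]
These rational functions do not depend on $V_x$. On the real axis $\Sigma'\ge1+\tau^2$, so $\Sigma$ increases between its poles, and $\tau$ has no other poles.

The eigenvalues with $\Pi_E(x,x)>0$ are the solutions of $\Sigma(E)=V_x$. Taking residues, we find $\Pi_E(x,x)=1/\Sigma'(E)$ and $\Pi_E(y,x)=\tau(E)/\Sigma'(E)$. The substitution $V_x=\Sigma(E)$ now gives
\[
\int_\R q_\Lambda(x,y)\,\dd V_x=\int_\R\ \sum_{E\in I:\ \Sigma(E)=V_x}\frac{|\tau(E)|^s}{\Sigma'(E)}\,\dd V_x=\int_I|\tau(E)|^s\,\dd E .
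\]
Hence $\EE\,q_\Lambda(x,y)\le K\int_I\sum_{x'\sim x}F_E(x',y)\,\dd E$. By \eqref{eq:sym} and the symmetry of $F_E$, the right side of \eqref{eq:corr} bounds $\EE\,Q_\Lambda(x,y)$.

Finally let $\Lambda\uparrow X$ along a sequence. Finitely supported functions form a core for $H$, so $H_\Lambda\to H$ in the strong resolvent sense. The spectral measures of the pair $(\delta_x,\delta_y)$ therefore converge weakly. They are supported in $[0,\infty)$, where $I$ is relatively open. The quantities $Q_\Lambda(x,y)$ and $Q(x,y;I)$ are their total variations on $I$, so $Q(x,y;I)\le\liminf Q_\Lambda(x,y)$. We conclude by Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:weak}]
By Theorem~\ref{thm:ils1} or Theorem~\ref{thm:ils2}, there is an $n$ such that (\textsf{ILS}$\,:n,E$) holds for all $E\in I=[0,E_0)$. In the first case we take $E_0=1/n$. In the second case, $\varepsilon\le C_0\lambda^{2/(1+\alpha)}|\log\lambda|$ for small $\lambda$, with $C_0=5760\Delta^2A$. So $E_0$ may be taken as stated.

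Theorem~\ref{thm:decay} bounds $\|F_E\|_\gamma$ uniformly in $E\in I$. Using Lemma~\ref{lem:corr} and $Q(x,x;I)\le1$, we obtain
\[
\sum_y\ee^{\gamma d(x,y)}\,\EE\,Q(x,y;I)\le1+K\Delta\,\ee^\gamma E_0\,\sup_{E\in I}\|F_E\|_\gamma .
\]
This is \eqref{eq:loc}.

In particular, almost surely $\sum_y\ee^{\gamma d(x,y)}Q(x,y;I)<\infty$ for all $x$. The vectors $\ee^{-itH}\one_I(H)\delta_x$, $t\in\R$, are then dominated by the single $\ell^2$ function $Q(\cdot,x;I)$. They form a relatively compact set. By the RAGE theorem, $\one_I(H)\delta_x$ lies in the pure point subspace for every $x$.

For an eigenvalue $E\in I$, the vectors $\one_{\{E\}}(H)\delta_x$, $x\in X$, span a dense subspace of the eigenspace. They too are dominated by $Q(\cdot,x;I)$. The Gram--Schmidt procedure produces an orthonormal basis of finite linear combinations of them, and these have the asserted decay.
\end{proof}

\section{Quantum Graphs}\label{sec:qg}

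In this section we prove Theorem~\ref{thm:qg}. The constants $c,C>0$ depend only on $\Delta$, $K$ and $q$, and $E$ is always in $[0,1]$.

\subsection{Reduction to the vertices}
For finite $\Lambda\subset X$, let $H^\Gamma_\Lambda$ be defined by restricting the form to functions which vanish at all vertices outside $\Lambda$. The edges which do not meet $\Lambda$ decouple, and their spectrum lies in $[\pi^2,\infty)$. Below $\pi^2$ there are thus only finitely many eigenvalues.

For $t\in[-1,q]$ and $\xi\in\C^2$, let $\psi_{t,\xi}$ solve $-\psi''+t\psi=0$ on $[0,1]$ with boundary values $\xi$. Then
\[
\int_0^1\big(|\psi_{t,\xi}'|^2+t|\psi_{t,\xi}|^2\big)=\langle\xi,N(t)\xi\rangle,\qquad
N(t)=\begin{pmatrix}b(t)&-a(t)\\-a(t)&b(t)\end{pmatrix},
\]
where $a(t)=\sqrt t/\sinh\sqrt t$ and $b(t)=\sqrt t\coth\sqrt t$. On $[-1,q]$ these functions are smooth and positive. Moreover $a$ is strictly decreasing, $b$ is increasing, and $a(0)=b(0)=1$. As $\psi_{t,\xi}$ minimizes the integral for given boundary values, differentiation in $t$ and compactness give
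\begin{equation}\label{eq:mono}
c|\xi|^2\le\langle\xi,N'(t)\xi\rangle=\|\psi_{t,\xi}\|^2\le C|\xi|^2 .
\end{equation}

Let $M(E)=\sum_eN(\omega_e-E)$, where each summand acts on the endpoints of $e$. Let $M_\Lambda(E)$ be its restriction to $\ell^2(\Lambda)$. The eigenfunctions of $H^\Gamma_\Lambda$ with eigenvalue $E$ are exactly the edgewise solutions whose vertex values lie in $\ker M_\Lambda(E)$.

In the rest of this section $G_\Lambda$ denotes $M_\Lambda(E)^{-1}$, and $F_E$ is defined from it as before. For fixed $E$ the inverse exists almost surely. Indeed, $\det M_\Lambda(E)$ is real analytic in $\omega$, and by \eqref{eq:mono} it does not vanish identically.

\subsection{Decay of the Green function}
We use the monotonicity idea behind Stollmann's lemma \cite{St}, which also underlies the Wegner estimates of \cite{Sa}.

\begin{lem}\label{lem:qg1}
There exist $n$, $\gamma>0$ and $C$, depending only on $\Delta,K,q$, such that $\|F_E\|_\gamma\le C$ for all $E\in[0,1/n]$.
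\end{lem}
\begin{proof}
We first prove the analogue of Lemma~\ref{lem:weg}. Let $z,v\in\Lambda$, and choose edges $e\ni z$ and $e'\ni v$. Let $T$ be the set of their endpoints in $\Lambda$. The $T\times T$ block of $G_\Lambda$ is the inverse of a real symmetric Schur complement. This matrix depends on $\omega_e,\omega_{e'}$ only through the summands of $M(E)$ belonging to $e$ and $e'$.

By \eqref{eq:mono}, if $\omega_e$ and $\omega_{e'}$ are increased at unit speed, each of its at most four eigenvalues increases at speed at least $c$. On each line in the direction $(1,1)$, the block of $G_\Lambda$ therefore has norm larger than $t$ on a set of length at most $C/t$. Integrating over these lines in $[0,q]^2$, or over $[0,q]$ if $e=e'$, gives the conditional tail bound $C/t$. Hence
\begin{equation}\label{eq:wegqg}
\EE\big(|G_\Lambda(z,v)|^s\ \big|\ (\omega_f)_{f\ne e,e'}\big)\le Cn .
\end{equation}
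In particular $F_E\le Cn$.

Next, for $u\in\Lambda\setminus\{y\}$,
\[
G_\Lambda(u,y)=\sum_{u'\sim u}\frac{a(\omega_{uu'}-E)}{M(E)(u,u)}\,G_\Lambda(u',y).
\]
The coefficients are positive and satisfy
\[
\frac{a(\omega_{uu'}-E)}{M(E)(u,u)}\le\frac{a(\omega_{uu'}-E)}{b(-E)\deg u}\le\frac{\ee^{CE}a(\omega_{uu'})}{\deg u}.
\]
Let $d(x,y)>n$ and $E\le1/n$. Iterating $n$ times, we get
\[
|G_\Lambda(x,y)|\le C\sum_{w\subset\Lambda,\ w_0=x}\tilde p(w)\prod_{j<n}a(\omega_{w_jw_{j+1}})\ |G_\Lambda(w_n,y)| .
\]
Here $\tilde p$ is the law of the simple random walk, which also satisfies \eqref{eq:entropy}. The proof of (\textsf{GRE.2}) applies to $M_\Lambda(E)$, with an extra factor $a(\omega_{vv'}-E)\le C$ in each term.

Consider the term labelled by $w,v,v'$, as in the proof of Theorem~\ref{thm:decay}. Choose edges $e\ni w_n$ and $e'\ni v$ which are traversed by $w$. The factor $G_{\Lambda\setminus S(w)}(v',y)$ does not depend on the variable of any traversed edge, since both endpoints of such an edge lie in $S(w)$. We bound $a(\omega_e)$ and $a(\omega_{e'})$ by $1$ and apply \eqref{eq:wegqg}. Each further traversed edge $f$ then contributes independently a factor of at most
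\[
\EE\,a(\omega_f)^{1/2}\le\kappa:=\tfrac12+\tfrac12\,a\big(1/(2K)\big)^{1/2}<1 .
\]
There are at least $|S(w)|-3$ such edges. We obtain $F_E(x,y)\le\sum_{v'}k(x,v')F_E(v',y)$, where $k$ has range $n+1$ and
\[
\sum_{v'}k(x,v')\le Cn^2\sum_{w:\,w_0=x}\tilde p(w)\,\kappa^{|S(w)|-3}.
\]
The simple random walk is obtained from the walk with matrix $P$ by deleting the steps at which it stays in place. So $|S(w)|$ stochastically dominates $R$. By Corollary~\ref{cor:range}, the row sums of $k$ are at most $\frac14$ for a suitable $n$. Lemma~\ref{lem:iter} completes the proof.
\end{proof}

\subsection{Localization}
\begin{proof}[Proof of Theorem~\ref{thm:qg}]
Take $n$ and $\gamma$ from Lemma~\ref{lem:qg1}, and put $I=[0,1/n)$. Let $\Lambda$ be finite and contain the endpoints of $e$ and $e'$. Let $\Lambda_e$ be $\Lambda$ with the endpoints of $e$ removed.

We start with a spectral averaging bound. The form domain of $H^\Gamma_{\Lambda_e}$ has codimension $2$ in that of $H^\Gamma_\Lambda$, and the spectrum of $H^\Gamma_{\Lambda_e}$ in $[0,1]$ does not depend on $\omega_e$. By the min-max principle, the number of eigenvalues of $H^\Gamma_\Lambda$ below any $E\le1$ changes by at most $2$ as $\omega_e$ runs through $[0,q]$. These eigenvalues $E_j$ are non-decreasing Lipschitz functions of $\omega_e$. For Borel $\varphi\ge0$ vanishing outside $I$, the Feynman--Hellmann formula thus gives
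\begin{equation}\label{eq:aver}
\int_0^q\tr\big(\chi_e\varphi(H^\Gamma_\Lambda)\big)\,\dd\omega_e=\sum_j\int_0^q\varphi(E_j)\frac{\partial E_j}{\partial\omega_e}\,\dd\omega_e\le2\int_I\varphi(E)\,\dd E .
\end{equation}

Let $\Pi_E$ be the eigenprojections of $H^\Gamma_\Lambda$, and put
\[
\beta_E(e,e')=\|\chi_e\Pi_E\chi_{e'}\|,\qquad Q_\Lambda(e,e')=\sum_{E\in I}\beta_E(e,e').
\]
We have $\beta_E(e,e')^2\le\beta_E(e,e)\beta_E(e',e')$ and $\beta_E(e,e)\le\tr(\chi_e\Pi_E)$. So \eqref{eq:aver} gives $\EE\,Q_\Lambda(e,e')\le2K$ for all $e,e'$.

Now suppose that $e$ and $e'$ have no common endpoint. Put
\[
\tau_{e,e'}(E)=\sum_{y\in e'}\ \sum_{v\in e}\ \sum_{v'\sim v}|G_{\Lambda_e}(y,v';E)|,
\]
where $y$ and $v$ run over the endpoints. This function does not depend on $\omega_e$. It is defined outside the finite set $I\cap\sigma(H^\Gamma_{\Lambda_e})$. By \eqref{eq:aver}, almost surely $\chi_e\Pi_E=0$ for all $E$ in that set.

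For any other $E\in I$, let $\psi$ be an eigenfunction with eigenvalue $E$. The equation $M_\Lambda(E)\psi=0$ for its vertex values gives
\[
\psi(y)=\sum_{v\in e}\sum_{v'\sim v}G_{\Lambda_e}(y,v';E)\,a(\omega_{vv'}-E)\,\psi(v)\qquad(y\in\Lambda_e).
\]
By \eqref{eq:mono}, it follows that $\|\chi_{e'}\psi\|\le C\tau_{e,e'}(E)\|\chi_e\psi\|$. Hence $\beta_E(e,e')\le C\tau_{e,e'}(E)\beta_E(e,e)$. Using \eqref{eq:aver} once more,
\[
\EE\sum_{E\in I}\beta_E(e,e)^{1-s}\beta_E(e,e')^s\le C\,\EE\tr\big(\chi_e(\one_I\tau_{e,e'}^s)(H^\Gamma_\Lambda)\big)\le C\int_I\ \sum_{y\in e'}\sum_{v\in e}\sum_{v'\sim v}F_E(v',y)\,\dd E .
\]
The same holds with $e$ and $e'$ exchanged. As in \eqref{eq:sym}, the mean of the two bounds dominates $\EE\,Q_\Lambda(e,e')$. The result does not depend on $\Lambda$. By Lemma~\ref{lem:qg1}, its sum over $e'$ with the weight $\ee^{\gamma d(e,e')}$ is bounded uniformly in $e$.

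Compactly supported functions form a core for the form of $H^\Gamma$. By monotone convergence of forms, $H^\Gamma_\Lambda\to H^\Gamma$ in the strong resolvent sense as $\Lambda\uparrow X$. Arguing as in Lemma~\ref{lem:corr}, for each pair of unit vectors supported in $e$ and $e'$, we get
\[
\sup_{|f|\le\one_I}\|\chi_ef(H^\Gamma)\chi_{e'}\|\le\liminf Q_\Lambda(e,e').
\]
Fatou's lemma gives the first assertion.

Almost surely, for every $\phi$ supported in one edge, the vectors $\ee^{-itH^\Gamma}\one_I(H^\Gamma)\phi$ thus have uniformly small tails. They are also bounded in $W^{1,2}$, so they form a relatively compact set. The second assertion now follows as in Section~\ref{sec:dyn}.
\end{proof}

\section{Appendix}\label{sec:app}

We give here the two proofs postponed from Section~\ref{sec:model}.

\begin{proof}[Proof of Lemma~\ref{lem:iter}]
Let $F_0(x,y)=B$ if $d(x,y)\le n$, and $F_0(x,y)=0$ otherwise. Then $F\le F_0+kF$ everywhere. Since $k^jF\le4^{-j}B\to0$, iteration gives $F\le\sum_{j\ge0}k^jF_0$.

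We have $\ee^{\gamma(n+1)}=2$, so $\|k\|_\gamma\le\frac12$. A ball of radius $n$ has at most $\Delta^{n+1}$ vertices, so $\|F_0\|_\gamma\le2B\Delta^{n+1}$. Summing the geometric series proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spec}]
Both operators are non-negative. Given $\varepsilon>0$, choose a finite non-empty set $S$ with at most $\varepsilon|S|$ boundary edges. The unit vector $\phi=|S|^{-1/2}\one_S$ satisfies
\[
\|L\phi\|^2\le2\Delta\langle\phi,L\phi\rangle\le2\Delta\varepsilon .
\]
Since $X$ is infinite and quasi-transitive, $S$ has infinitely many images under automorphisms which are at mutual distance at least $2$.

Let $E\in\supp\mu$. By the Borel--Cantelli lemma, almost surely $|V-E|\le\varepsilon$ on one of these images. Then $E$ is within $\varepsilon+\sqrt{2\Delta\varepsilon}$ of $\sigma(H)$. Letting $\varepsilon\to0$ along a sequence, and $E$ run over a countable dense subset of $\supp\mu$, we obtain $\supp\mu\subset\sigma(H)$.

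For the quantum graph, almost surely there is an image $S'$ such that $\omega_e\le\varepsilon$ on all edges meeting $S'$. Let $\psi$ be the function which is linear on each edge and has vertex values $\one_{S'}$. Then $\|\psi\|^2\ge|S|/3$ and $\|\psi'\|^2\le\varepsilon|S|$. Its Rayleigh quotient is at most $4\varepsilon$.
\end{proof}

\end{document}
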